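\documentclass[11pt, a4paper]{amsart}
\usepackage{amsfonts,amsmath,amssymb,enumerate,hyperref}
\theoremstyle{plain}
\newtheorem{master}{Master}[section]
\newtheorem{prop}[master]{Proposition}
\newtheorem{thm}[master]{Theorem}
\newtheorem{fact}[master]{Fact}
\newtheorem{lem}[master]{Lemma}
\newtheorem{cor}[master]{Corollary}
\newtheorem{question}[master]{Question}
\theoremstyle{definition}
\newtheorem{defin}[master]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[master]{Remark}
\numberwithin{equation}{section}

\newcommand{\Int}{\mathbb{Z}}
\newcommand{\Rea}{\mathbb{R}}
\newcommand{\Tor}{\mathbb{T}}
\newcommand{\Ab}{\mathbb{A}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Aut}{\mathrm{Aut}(\mu)}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\tv}{\mathrm{tv}}

\begin{document}
\title[The group generated by a generic transformation]{The closed group generated by a generic measure preserving transformation}
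\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a closed abelian subgroup $\Ab$ of the group of measure preserving transformations of a Lebesgue space such that the closed group generated by a generic transformation is conjugate to $\Ab$. Hence generic transformations generate isomorphic groups, and their centralizers are conjugate. This solves a problem going back to Glasner and Weiss and to Melleray and Tsankov. The previous candidate, $L_0(\Tor)$, was excluded by Solecki.

More generally, for every countably infinite abelian group $\Gamma$ we show that the closure of a generic measure preserving action of $\Gamma$ is unique up to conjugacy, and we classify the groups that arise. Every unbounded $\Gamma$ gives the same group $\Ab$, which is a L\'evy group.
\end{abstract}
\maketitle

\section*{Introduction}
Doucha proved in \cite{Do} that on a countable abelian group isomorphic to the direct sum of infinitely many copies of itself, comeager many invariant metrics have one and the same completion. We adapt the mechanism behind this theorem to ergodic theory. Throughout, $\Aut$ is the Polish group of measure preserving transformations of a standard non-atomic probability space $(X,\mu)$, with the weak topology. A property is \emph{generic} if it holds on a comeager set.

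\subsection*{Generic transformations}
Every conjugacy class in $\Aut$ is meager, and Foreman and Weiss \cite{FoWe} showed that the conjugacy action is even turbulent. On the other hand, the closed groups $\overline{\langle T\rangle}$ generated by generic transformations $T$ have much in common. Such a group is the centralizer of $T$ (Chacon and Schwartzbauer \cite{ChSc}). It contains roots of $T$ of all orders (King \cite{Ki2}) and a flow through $T$ (de la Rue and de Sam Lazaro \cite{RuSa}). Its action on $X$ is whirly (Glasner and Weiss \cite{GlWe}), it is extremely amenable (Melleray and Tsankov \cite{MeTs}), and it contains an increasing sequence of tori with dense union (Solecki \cite{So1}).

This leads to the following problem, see \cite{MeTs} and \cite{So2}. \emph{Is there a single Polish group that is isomorphic to $\overline{\langle T\rangle}$ for a generic $T\in\Aut$?} For a generic unitary operator the answer is positive, and the group is $L_0(\Tor)$, the group of measurable circle-valued functions \cite{MeTs}. Glasner and Weiss asked whether $L_0(\Tor)$ is the answer for $\Aut$ too, and Solecki \cite{So2} proved that it is not. To our knowledge the problem itself has remained open. We show that the group exists, and that its action on $X$ is unique as well.

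\begin{thm}\label{intro_thm1}
There is a closed abelian subgroup $\Ab\leq\Aut$ such that, for a generic $T\in\Aut$, the group $\overline{\langle T\rangle}$ is conjugate to $\Ab$ in $\Aut$.
\end{thm}

Thus one abelian group meets the conjugacy classes of comeager many transformations. The theorem can also be read as follows.

\begin{cor}\label{intro_cor1}
There is a comeager set $\mathcal{C}\subseteq\Aut$ such that for all $S,T\in\mathcal{C}$, some conjugate of $S$ generates the same closed group as $T$. In particular, this conjugate commutes with $T$ and is a weak limit of powers of $T$.
\end{cor}

\subsection*{Generic actions of abelian groups}
The same problem makes sense for the Polish space $\Hom(\Gamma,\Aut)$ of actions of any countable abelian group $\Gamma$. Let $q$ be the least positive integer for which $q\Gamma$ is finite, and let $q=0$ if there is none. We call the pair $(q,q\Gamma)$ the \emph{type} of $\Gamma$. Its second entry is a finite group, considered up to isomorphism. The groups of type $(0,0)$ are precisely the \emph{unbounded} ones, that is, those not of finite exponent.

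\begin{thm}\label{intro_thm2}
For every type $(q,E)$ of a countably infinite abelian group there is a closed abelian subgroup $\Ab(q,E)\leq\Aut$ with the following property. If $\Gamma$ is a countable abelian group of type $(q,E)$, then for a generic $\alpha\in\Hom(\Gamma,\Aut)$ the closure of $\alpha(\Gamma)$ is equal to the centralizer of $\alpha(\Gamma)$ and is conjugate to $\Ab(q,E)$.

Different types give non-isomorphic groups.
\end{thm}

Theorem \ref{intro_thm1} is the case $\Gamma=\Int$, with $\Ab=\Ab(0,0)$. The same group arises from $\Int^d$, from $\mathbb{Q}$ and from $\mathbb{Q}/\Int$. Since $\Ab(q,E)$ is constructed explicitly, properties of generic actions can be read off from it. The next statement strengthens the extreme amenability theorem of \cite{MeTs} for $\Aut$.

\begin{cor}\label{intro_cor2}
The closure of a generic action of a countably infinite abelian group of type $(q,E)$ is a L\'evy group if and only if $E=0$. In particular, a generic transformation generates a L\'evy group.
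\end{cor}

Two ideas come from \cite{Do}. The first is that an unbounded group has elements far from any given finite set, and that the behaviour of such an element can be prescribed freely (Proposition \ref{generate_prop}). The second is that one need not amalgamate exactly. One places a fresh copy of the new data beside the old data and arranges that corresponding generators are close (Proposition \ref{main_prop}). In \cite{Do} this is done by lowering a norm. Here it is done by means of exact Rokhlin towers for finite abelian groups. Such towers can be amalgamated, although finite actions in general cannot.

We replace the back-and-forth argument of \cite{Do} by a category argument of the kind used in \cite{Ki2} and \cite{MeTs}. For related recent work on generic metric groups, see Codenotti and Lupini \cite{CoLu}.

\section{Definitions and preliminaries}
Abelian groups are written additively, even when they are subgroups of $\Aut$. All standard non-atomic probability spaces are isomorphic, so we may choose a convenient model of $(X,\mu)$. The space $\Hom(\Gamma,\Aut)$ carries the topology of pointwise convergence.

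We fix a pair $(q,E)$ such that either $q\geq 2$ and $E$ is a finite abelian group, or $q=0$ and $E=0$. The type of every infinite abelian group has this form. We also fix a prime $p$ dividing $q$, which is arbitrary if $q=0$. A reader interested only in Theorem \ref{intro_thm1} may take $q=0$ and $E=0$ everywhere.

\begin{defin}
A \emph{$(q,E)$-group} is a finite abelian group $A$ that contains $E$ as a subgroup and satisfies $qA\subseteq E$.
\end{defin}

Thus the $(0,0)$-groups are all finite abelian groups. If $A$ is a subgroup of abelian groups $B$ and $C$, we write
$$B+_AC=(B\times C)/\{(a,-a):a\in A\}.$$
This group contains $B$ and $C$, is generated by them, and satisfies $B\cap C=A$. If $E\leq A$ and $B,C$ are $(q,E)$-groups, then so is $B+_AC$.

\begin{defin}
Let $A\leq C$ be finite abelian groups. A \emph{projection} is a map $\pi:C\to A$ such that $\pi(a+c)=a+\pi(c)$ for all $a\in A$ and $c\in C$.
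\end{defin}

A projection need not be a homomorphism. Its values on a set of coset representatives can be chosen arbitrarily, so projections always exist. All fibres of a projection have the same size.

\begin{fact}\label{bounded_fact}
Let $\Gamma$ be an abelian group of type $(q,E)$ with $q\geq 2$, and let $\Lambda\leq\Gamma$ be finite. Then there is $\gamma\in\Gamma$ of order $q$ with $\langle\gamma\rangle\cap\Lambda=0$.
\end{fact}
\begin{proof}
The group $\Gamma$ has finite exponent. By Pr\"ufer's theorem it is a direct sum of cyclic groups of prime power orders, and only finitely many orders occur. The group $k\Gamma$ is finite exactly when $k$ is divisible by every order that occurs infinitely often. So $q$ is the least common multiple of these orders.

The subgroup $\Lambda$ lies in the sum of finitely many summands. For each prime $\ell$ dividing $q$, choose a summand outside these whose order is the $\ell$-part of $q$. Let $\gamma$ be the sum of generators of the chosen summands.
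\end{proof}

The following fact is standard; compare the category-preserving maps of \cite{MeTs}.

\begin{fact}\label{category_fact}
Let $\Psi:Y\to Z$ be a continuous map between Polish spaces. Suppose that $\Psi(Y)$ is dense and that the image of every non-empty open set is somewhere dense. Then the image of every dense $G_\delta$ set is comeager.
\end{fact}
\begin{proof}
The preimage of a closed nowhere dense set is closed with empty interior. Hence preimages of meager sets are meager. Let $Y_0\subseteq Y$ be a dense $G_\delta$ set. The set $\Psi(Y_0)$ is analytic, so it has the Baire property \cite[21.6]{Ke}. If it is not comeager, then $\Psi(Y_0)\cap W$ is meager for some non-empty open $W$. Then $Y_0\cap\Psi^{-1}(W)$ is meager, which is impossible because $\Psi^{-1}(W)$ is open and non-empty.
\end{proof}

Finite sets carry the uniform probability measure, denoted by $\Prob$. If $u$ and $v$ are random variables with values in the same finite set, possibly defined on different spaces, then $\tv(u,v)$ is the total variation distance between their laws. This is the largest difference between the probabilities that the two laws give to one set.

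Let $\alpha$ be an action of an abelian group $\Lambda$ on $X$, let $z$ be a measurable map from $X$ to a finite set $\Sigma$, and let $K\subseteq\Lambda$ be finite. The \emph{$K$-name} is the random variable
$$z^{\alpha,K}(\omega)=\big(z(\alpha(\gamma)\omega)\big)_{\gamma\in K}\in\Sigma^K.$$
A homomorphism $\theta$ from $\Lambda$ to a finite abelian group $B$ gives an action on $B$ by translations, and we use the same notation for it. The next two lemmas are familiar facts in the form that we need.

\begin{lem}\label{match_lem}
Let $\alpha,\beta\in\Hom(\Gamma,\Aut)$, let $z,y:X\to\Sigma$ be measurable, and let $K\subseteq\Gamma$ be finite with $0\in K$. Suppose that $\tv(z^{\alpha,K},y^{\beta,K})\leq\eta$. Then there is $R\in\Aut$ such that $\mu\{z\circ R\neq y\}\leq\eta$ and
$$\mu\{z\circ R\beta(\gamma)R^{-1}\neq z\circ\alpha(\gamma)\}\leq 2\eta\quad\text{for all }\gamma\in K.$$
\end{lem}
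\begin{proof}
Put $u=y^{\beta,K}$ and $v=z^{\alpha,K}$. We have $\sum_s\min(\mu\{u=s\},\mu\{v=s\})\geq1-\eta$. Since $\mu$ is non-atomic, there is $R\in\Aut$ such that $v\circ R=u$ on a set $X_0$ of measure at least $1-\eta$. The coordinate $0$ gives $z\circ R=y$ on $X_0$. If both $\omega$ and $\beta(\gamma)\omega$ lie in $X_0$, then
$$z(R\beta(\gamma)\omega)=y(\beta(\gamma)\omega)=z(\alpha(\gamma)R\omega).$$
This holds outside a set of measure at most $2\eta$. It remains to replace $\omega$ by $R^{-1}\omega$.
\end{proof}

\begin{lem}\label{finite_lem}
Let $\Lambda$ be a finitely generated abelian group with $q\Lambda\subseteq E\leq\Lambda$. Let $\alpha\in\Hom(\Lambda,\Aut)$, let $x:X\to\Sigma$ be measurable, let $K\subseteq\Lambda$ be finite, and let $\eta>0$. Then there are a $(q,E)$-group $B$, a homomorphism $\theta:\Lambda\to B$ that is the identity on $E$, and a map $z:B\to\Sigma$ such that
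$$\tv(z^{\theta,K},x^{\alpha,K})<\eta.$$
\end{lem}
\begin{proof}
Write $\Lambda=\Int^r\times\Lambda_0$ with $\Lambda_0$ finite, so that $E\leq\Lambda_0$. The set $Q=\{0,\dots,N-1\}^r\times\Lambda_0$ is a transversal for $\bar\Lambda=\Lambda/N\Int^r$. For large $N$, the proportion of $\lambda\in Q$ with $\lambda+K\not\subseteq Q$ is less than $\eta/2$. Let $H=(\Int/p\Int)^j$. For large $j$ there is a map $w:H\to\Sigma^Q$ with $\tv(w,x^{\alpha,Q})<\eta/2$. Put
$$B=\bar\Lambda\times H,\qquad\theta(\lambda)=(\bar\lambda,0),\qquad z(\bar\lambda,h)=w(h)(\lambda)\quad\text{for }\lambda\in Q.$$
The map $\theta$ embeds $E$, and $qH=0$. So $B$ is a $(q,E)$-group.

Fix $\lambda\in Q$ with $\lambda+K\subseteq Q$. The $K$-name of $(\bar\lambda,h)$ is $(w(h)(\lambda+\gamma))_{\gamma\in K}$. For a random $h$, its law is within $\eta/2$ of the law of $x^{\alpha,K}\circ\alpha(\lambda)$, which is the law of $x^{\alpha,K}$. Averaging over $\lambda\in Q$ finishes the proof.
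\end{proof}

\section{Groups with an extension property for towers}
Suppose that a finite abelian group $A$ acts on $X$ and that $x:X\to A$ satisfies $x(a\omega)=x(\omega)+a$. Then the fibres of $x$ are the levels of an exact Rokhlin tower, and $x$ is uniformly distributed. We build an action in which every abstract refinement of a tower is realized. It is a $(C,F)$-action in the sense of \cite{Da}, with the parameters chosen as in the construction of a Fra\"iss\'e limit.

\begin{prop}\label{tower_prop}
There are a standard non-atomic probability space $(X,\mu)$, a chain $E=A_0\leq A_1\leq\cdots$ of $(q,E)$-groups whose union $D$ is a subgroup of $\Aut$, and measurable maps $x_n:X\to A_n$, with the following properties.
\begin{enumerate}[\upshape(T1)]
\item $x_n(a\omega)=x_n(\omega)+a$ for all $a\in A_n$.
\item The maps $x_n$ generate the $\sigma$-algebra. For $m\geq n$ there is a projection $\pi_{m,n}:A_m\to A_n$ with $x_n=\pi_{m,n}\circ x_m$.
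\item Let $C\geq A_n$ be a $(q,E)$-group and let $\pi:C\to A_n$ be a projection. Then $C$ can be embedded in $D$, identically on $A_n$, so that some measurable map $x_C:X\to C$ satisfies
$$x_C(c\omega)=x_C(\omega)+c\quad\text{for all }c\in C,\qquad\pi\circ x_C=x_n.$$
\end{enumerate}
\end{prop}
\begin{proof}
We construct the groups $A_m$ and projections $\pi_{m+1,m}:A_{m+1}\to A_m$ by recursion. The projections $\pi_{m,n}$ are their compositions, and $\pi_{n,n}$ is the identity. Once $A_n$ is known, there are only countably many pairs $(C,\pi)$ as in (T3), up to isomorphism over $A_n$. So we can arrange that each such pair is treated at some step $m\geq n$.

Suppose that $(C,\pi)$, with $C\geq A_n$, is treated at step $m$. Put $A_{m+1}=A_m+_{A_n}C$, and for $a\in A_m$ and $c\in C$ define
$$\pi_{m+1,m}(a+c)=a+\pi(c),\qquad\rho(a+c)=\pi_{m,n}(a)+c.$$
Both maps are well defined, because $\pi$ and $\pi_{m,n}$ commute with translations by $A_n$. The first is a projection onto $A_m$ and the second is a projection onto $C$. Moreover,
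\begin{equation}\label{amalgam_eq}
\pi(\rho(a+c))=\pi_{m,n}(a)+\pi(c)=\pi_{m+1,n}(a+c).
\end{equation}

Let $X$ be the inverse limit of the finite sets $A_m$ along the projections, and let $x_m$ be the coordinate maps. Projections preserve the uniform measures, so these measures have an inverse limit $\mu$. Every group $A_n\times\Int/p\Int$ embeds in a later group of the chain. Hence $|A_m|\to\infty$ and $\mu$ is non-atomic.

For $a\in A_n$, define $a\omega$ by $x_m(a\omega)=x_m(\omega)+a$ for all $m\geq n$. This is consistent and defines a free, measure preserving action of $D$. Properties (T1) and (T2) are clear. For (T3) take $x_C=\rho\circ x_{m+1}$ and use \eqref{amalgam_eq}.
\end{proof}

\begin{remark}
It matters that we amalgamate over towers. Let $\Int/3\Int$ rotate the binary words of length $3$ and even weight, and let a second copy of it rotate the words of odd weight. In both actions the first letter is a fair coin. However, the two actions cannot be amalgamated into an action of an abelian group so that the coins coincide. Such an amalgam would produce a binary $3\times3$ matrix with even rows and odd columns.
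\end{remark}

We fix the objects given by Proposition \ref{tower_prop} for the rest of the paper.

\begin{defin}
The group $\Ab(q,E)$ is the closure of $D$ in $\Aut$.
\end{defin}

For $R,S\in\Aut$ put
$$d_n(R,S)=\mu\{x_n\circ R\neq x_n\circ S\}.$$
These are right-invariant pseudometrics. By (T2) they increase with $n$ and together generate the weak topology. By (T1),
\begin{equation}\label{dist_eq1}
d_n(S,t)=\mu\{\omega:x_n(S\omega)\neq x_n(\omega)+t\}\quad\text{for }t\in A_n.
\end{equation}
In the situation of (T3), the map $x_C$ is uniformly distributed, so
\begin{equation}\label{dist_eq2}
d_n(c,c')=\Prob\{b\in C:\pi(b+c)\neq\pi(b+c')\}\quad\text{for }c,c'\in C.
\end{equation}

\begin{prop}\label{type_prop}
The abstract group $\Ab(q,E)$ has type $(q,E)$.
\end{prop}
\begin{proof}
We apply (T3) with $n=0$. If $q=0$, then every finite abelian group embeds in $D$, so $\Ab(0,0)$ is unbounded.

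Let $q\geq2$. We have $qD\subseteq E$, so $q\Ab(q,E)\subseteq E$ by continuity. Each $e\in E$ is a multiple of $q$ in the $(q,E)$-group $(E\times\Int)/\langle(e,-q)\rangle$, which embeds in $D$. Thus $q\Ab(q,E)=E$. Finally, $D$ contains $(\Int/q\Int)^j$ for every $j$, so $k\Ab(q,E)$ is infinite for $1\leq k<q$.
\end{proof}

The next argument is the classical weak closure argument of \cite{ChSc} and \cite{Ki1}. It is short here because the towers are exact.

\begin{prop}\label{centralizer_prop}
The group $\Ab(q,E)$ is its own centralizer in $\Aut$.
\end{prop}
\begin{proof}
Let $S$ commute with $D$, and fix $n$ and $\varepsilon>0$. By (T2) there are $m\geq n$ and $h:A_m\to A_n$ with $\mu\{x_n\circ S\neq h\circ x_m\}<\varepsilon$. The sets $a\{x_m=0\}$, for $a\in A_m$, partition $X$. By averaging over $\{x_m=0\}$ we find a point $\omega_0$ such that $Sa\omega_0=aS\omega_0$ for all $a\in A_m$ and
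$$\Prob\{a\in A_m:x_n(Sa\omega_0)\neq h(a)\}<\varepsilon.$$
Put $c=x_m(S\omega_0)$. Then $x_n(Sa\omega_0)=\pi_{m,n}(a+c)$. Since $x_n(c\omega)=\pi_{m,n}(x_m(\omega)+c)$ and $x_m$ is uniformly distributed, we get $\mu\{x_n\circ c\neq h\circ x_m\}<\varepsilon$. Hence $d_n(S,c)<2\varepsilon$, and $S$ lies in the closure of $D$.
\end{proof}

\section{Generic actions}
Let $\Gamma$ be a countable abelian group of type $(q,E)$, and identify $q\Gamma$ with $E$. Let $\mathcal{P}_0$ be the set of homomorphisms $\Gamma\to D$ that are the identity on $E$. Let $\mathcal{P}$ be the closure of $\mathcal{P}_0$ in $\Hom(\Gamma,\Aut)$. It is a Polish space, and its elements take values in $\Ab(q,E)$. We study the continuous map
$$\Psi:\Aut\times\mathcal{P}\to\Hom(\Gamma,\Aut),\qquad\Psi(R,\beta)=R\beta R^{-1}.$$

Every non-empty open subset of $\mathcal{P}$ contains a set of the form
$$O(\beta_0,F,n,\varepsilon)=\{\beta\in\mathcal{P}:d_n(\beta(f),\beta_0(f))<\varepsilon\text{ for all }f\in F\},$$
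where $\beta_0\in\mathcal{P}_0$, the set $F$ is finite, $E\subseteq F\subseteq\Gamma$, and $\beta_0(F)\subseteq A_n$. We always assume these conditions when we use this notation. The set only shrinks if we enlarge $F$ and $n$ or decrease $\varepsilon$.

\begin{lem}\label{extend_lem}
Let $\Lambda$ be finitely generated with $E\leq\Lambda\leq\Gamma$. Every homomorphism $\beta:\Lambda\to D$ that is the identity on $E$ extends to an element of $\mathcal{P}_0$.
\end{lem}
\begin{proof}
Since $\Gamma$ is countable, it is enough to extend $\beta$ to $\Lambda'=\Lambda+\langle\gamma\rangle$ for one $\gamma\in\Gamma$. If no positive multiple of $\gamma$ lies in $\Lambda$, put $\beta(\gamma)=0$. Otherwise $\Lambda$ has finite index in $\Lambda'$. Choose $n$ with $\beta(\Lambda)\subseteq A_n$ and put
\begin{equation}\label{pushout_eq}
C=(A_n\times\Lambda')/\{(\beta(\lambda),-\lambda):\lambda\in\Lambda\}.
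\end{equation}
This finite group contains $A_n$, and the natural map $\Lambda'\to C$ extends $\beta$. Since $q\Lambda'\subseteq E$, it is a $(q,E)$-group. By (T3), applied with any projection, it embeds in $D$ identically on $A_n$.
\end{proof}

We first show that the generic element of $\mathcal{P}$ fills the whole group. Any prescribed element of $D$ can be approximated by the image of a far element of $\Gamma$, at almost no cost to the finitely many values that have already been chosen.

\begin{prop}\label{generate_prop}
The set $\mathcal{G}$ of those $\beta\in\mathcal{P}$ for which $\beta(\Gamma)$ is dense in $\Ab(q,E)$ is a dense $G_\delta$ subset of $\mathcal{P}$.
\end{prop}
\begin{proof}
The set $\mathcal{G}$ is the intersection of the open sets
$$\{\beta\in\mathcal{P}:d_k(\beta(\gamma),t)<1/k\text{ for some }\gamma\in\Gamma\},\qquad t\in D,\ k\geq 1.$$
To see that these are dense, it suffices to prove the following. Given $O=O(\beta_0,F,n,\varepsilon)$ and $t\in A_n$, there are $\beta\in O$ and $\gamma\in\Gamma$ with $d_n(\beta(\gamma),t)<\varepsilon$. We may enlarge $F$ and $n$ while proving it. Write $\Lambda=\langle F\rangle$ and $A=A_n$. By Lemma \ref{extend_lem}, we only have to define $\beta$ on a finitely generated subgroup containing $\Lambda$ and $\gamma$.

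\medskip
\noindent{\bf Case 1:} $q\geq2$. Since $qt\in E=q\Gamma$, we may assume that $F$ contains an element $\gamma_0$ with $q\gamma_0=qt$. Then $t'=t-\beta_0(\gamma_0)$ satisfies $qt'=0$. The group $\Lambda$ is finite, so Fact \ref{bounded_fact} gives $\gamma_1$ of order $q$ with $\langle\gamma_1\rangle\cap\Lambda=0$. Let $\beta$ agree with $\beta_0$ on $\Lambda$ and send $\gamma_1$ to $t'$. Then $\beta(\gamma_0+\gamma_1)=t$.

\medskip
\noindent{\bf Case 2:} $q=0$ and $\Gamma$ is a torsion group. Then $\Lambda$ is finite and $\Gamma/\Lambda$ is unbounded. Choose $\gamma$ whose order $L$ in $\Gamma/\Lambda$ exceeds $1/\varepsilon$. Form the group $C$ as in \eqref{pushout_eq}, using the restriction of $\beta_0$ to $\Lambda$, and let $\beta:\Lambda+\langle\gamma\rangle\to C$ be the natural map. It agrees with $\beta_0$ on $\Lambda$. Every element of $C$ is uniquely of the form $a+j\beta(\gamma)$ with $a\in A$ and $0\leq j<L$. Define a projection by
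$$\pi(a+j\beta(\gamma))=a+jt,$$
and embed $C$ in $D$ by (T3). For $b=a+j\beta(\gamma)$ we have $\pi(b+\beta(\gamma))=\pi(b)+t$ unless $j=L-1$. By \eqref{dist_eq2}, $d_n(\beta(\gamma),t)\leq1/L<\varepsilon$.

\medskip
\noindent{\bf Case 3:} $\Gamma$ has an element of infinite order. Then $q=0$, and we may assume that $F$ contains such an element. So there is a surjective homomorphism $\varphi:\Lambda\to\Int$. Choose an integer $L>\max_{f\in F}|\varphi(f)|/\varepsilon$ and $\gamma\in\Lambda$ with $\varphi(\gamma)=L$. Put $t'=t-\beta_0(\gamma)\in A$ and $N=|A|$, and define
$$C=A\times\Int/NL\Int,\qquad\beta(\lambda)=(\beta_0(\lambda),\varphi(\lambda)),\qquad\pi(a,j)=a+\lfloor j/L\rfloor t'.$$
The projection $\pi$ is well defined because $Nt'=0$. Embed $C$ in $D$ by (T3).

For all $b\in C$ we have $\pi(b+\beta(\gamma))=\pi(b)+t$, so $d_n(\beta(\gamma),t)=0$. For $f\in F$ and $b=(a,j)$ we have $\pi(b+\beta(f))=\pi(b)+\beta_0(f)$ unless $\lfloor(j+\varphi(f))/L\rfloor\neq\lfloor j/L\rfloor$. The latter happens with probability at most $|\varphi(f)|/L<\varepsilon$. By \eqref{dist_eq2}, $\beta\in O$.
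\end{proof}

It remains to check the two hypotheses of Fact \ref{category_fact} for $\Psi$.

\begin{lem}\label{dense_lem}
The image of $\Psi$ is dense.
\end{lem}
\begin{proof}
Fix $\alpha\in\Hom(\Gamma,\Aut)$, a finite set $K$ with $E\subseteq K\subseteq\Gamma$, an index $m$, and $\eta>0$. Lemma \ref{finite_lem}, applied to $\Lambda=\langle K\rangle$ and $x=x_m$, gives $B$, $\theta$ and $z:B\to A_m$. Embed $B$ in $D$ by (T3), using any projection $B\to A_0=E$, and extend $\theta$ to $\beta\in\mathcal{P}_0$.

For $y=z\circ x_B$, the name $y^{\beta,K}$ has the same law as $z^{\theta,K}$. So Lemma \ref{match_lem} gives $R$ with $d_m(R\beta(\gamma)R^{-1},\alpha(\gamma))\leq2\eta$ for all $\gamma\in K$.
\end{proof}

In the last proof we had no control over $R$ and $\beta$. The main point of the paper is that both can be controlled when $\alpha$ already approximates every element of the group $A_n$ on the $n$-th tower.

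\begin{prop}\label{main_prop}
Let $U\subseteq\Aut$ and $O\subseteq\mathcal{P}$ be non-empty open sets. Then $\Psi(U\times O)$ is somewhere dense.
\end{prop}
\begin{proof}
We have $\Psi(R_0R,\beta)=R_0\Psi(R,\beta)R_0^{-1}$, and conjugation by $R_0$ is a homeomorphism of $\Hom(\Gamma,\Aut)$. So we may assume that $U$ contains the identity. After shrinking both sets, we may assume that
$$U=\{R:d_n(R,\mathrm{id})<3\varepsilon\},\qquad O=O(\beta_0,F,n,3\varepsilon).$$
Write $A=A_n$. Let $W$ be the set of all $\alpha\in\Hom(\Gamma,\Aut)$ such that
\begin{enumerate}[(W1)]
\item $d_n(\alpha(f),\beta_0(f))<\varepsilon$ for every $f\in F$;
\item for every $t\in A$ there is $\gamma_t\in\Gamma$ with $d_n(\alpha(\gamma_t),t)<\varepsilon$.
\end{enumerate}
The set $W$ is open. It contains $\mathcal{G}\cap O(\beta_0,F,n,\varepsilon)$, which is non-empty by Proposition \ref{generate_prop}. We show that $W$ lies in the closure of $\Psi(U\times O)$.

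Fix $\alpha\in W$ and elements $\gamma_t$ as in (W2). Let $K\subseteq\Gamma$ be any finite set containing $F$ and all the $\gamma_t$, and let $m\geq n$. Let $\eta\in(0,\varepsilon)$ be so small that the finitely many inequalities in (W1) and (W2) hold with $\varepsilon-\eta$ in place of $\varepsilon$. It suffices to find $R\in U$ and $\beta\in O$ with
\begin{equation}\label{goal_eq}
d_m(R\beta(\gamma)R^{-1},\alpha(\gamma))\leq2\eta\quad\text{for all }\gamma\in K.
\end{equation}

\medskip
\noindent{\bf Step 1:} \emph{a finite copy of $\alpha$.} Put $\Lambda=\langle K\rangle$. Lemma \ref{finite_lem} gives a $(q,E)$-group $B$, a homomorphism $\theta:\Lambda\to B$ that is the identity on $E$, and $z:B\to A_m$ with
\begin{equation}\label{copy_eq}
\tv(z^{\theta,K},x_m^{\alpha,K})<\eta.
\end{equation}
Put $\xi_0=\pi_{m,n}\circ z:B\to A$. By \eqref{dist_eq1}, the distances in (W1) and (W2) are probabilities of events determined by the name $x_m^{\alpha,K}$. Therefore
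\begin{align}
\Prob\{b\in B:\xi_0(b+\theta(f))\neq\xi_0(b)+\beta_0(f)\}&<\varepsilon\quad\text{for }f\in F,\label{F_eq}\\
\Prob\{b\in B:\xi_0(b+\theta(\gamma_t))\neq\xi_0(b)+t\}&<\varepsilon\quad\text{for }t\in A.\label{t_eq}
\end{align}

There is a map $\xi:B\to A$ such that
\begin{equation}\label{xi_eq}
\xi(b+e)=\xi(b)+e\quad\text{for all }b\in B,\ e\in E,\qquad\Prob\{\xi\neq\xi_0\}<\varepsilon.
\end{equation}
If $E=0$, take $\xi=\xi_0$. In general, choose a uniformly random point $b_0$ in each coset of $E$ and put $\xi(b_0+e)=\xi_0(b_0)+e$. The expected value of $\Prob\{\xi\neq\xi_0\}$ is the average over $e\in E$ of $\Prob\{b:\xi_0(b+e)\neq\xi_0(b)+e\}$. This is less than $\varepsilon$ by \eqref{F_eq}, because $E\subseteq F$ and $\theta(e)=\beta_0(e)=e$. So some choice satisfies \eqref{xi_eq}.

\medskip
\noindent{\bf Step 2:} \emph{placing the copy beside the tower.} Put $C=A+_EB$ and define
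$$\pi(a+b)=a+\xi(b)\quad\text{for }a\in A,\ b\in B.$$
By \eqref{xi_eq}, this is a well defined projection $C\to A$. Embed $C$ in $D$ by (T3), and extend $\theta:\Lambda\to B\leq D$ to $\beta\in\mathcal{P}_0$ by Lemma \ref{extend_lem}.

Fix a set $I\subseteq A$ of representatives of the cosets of $E$. We can write uniquely
$$x_C(\omega)=t(\omega)+b(\omega),\qquad t(\omega)\in I,\ b(\omega)\in B,$$
and the pair $(t(\omega),b(\omega))$ is uniformly distributed on $I\times B$. By (T3),
\begin{equation}\label{xn_eq}
x_n(\omega)=t(\omega)+\xi(b(\omega)),
\end{equation}
and for $\gamma\in\Lambda$,
\begin{equation}\label{action_eq}
t(\beta(\gamma)\omega)=t(\omega),\qquad b(\beta(\gamma)\omega)=b(\omega)+\theta(\gamma).
\end{equation}
For $f\in F$, formulas \eqref{dist_eq1}, \eqref{xn_eq} and \eqref{action_eq} give
$$d_n(\beta(f),\beta_0(f))=\Prob\{b\in B:\xi(b+\theta(f))\neq\xi(b)+\beta_0(f)\}.$$
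This is less than $3\varepsilon$, by \eqref{F_eq} and two uses of \eqref{xi_eq}. Hence $\beta\in O$.

\medskip
\noindent{\bf Step 3:} \emph{the conjugating map.} The observable $z(b(\omega))$ has the right names, but it ignores $t(\omega)$ and so need not resemble $x_n$. We correct this by reading it after a delay that depends on $t(\omega)$. Define $y:X\to A_m$ by
$$y(\omega)=z\big(b(\omega)+\theta(\gamma_{t(\omega)})\big).$$
The element $b'(\omega)=b(\omega)+\theta(\gamma_{t(\omega)})$ is uniformly distributed on $B$. By \eqref{action_eq} we have $y(\beta(\gamma)\omega)=z(b'(\omega)+\theta(\gamma))$ for $\gamma\in\Lambda$. Thus $y^{\beta,K}$ has exactly the law of $z^{\theta,K}$. By \eqref{copy_eq} and Lemma \ref{match_lem}, there is $R\in\Aut$ that satisfies \eqref{goal_eq} and $\mu\{x_m\circ R\neq y\}\leq\eta$.

Finally, $\pi_{m,n}(y(\omega))=\xi_0(b'(\omega))$. By \eqref{t_eq}, this equals $t(\omega)+\xi_0(b(\omega))$ outside a set of measure less than $\varepsilon$. By \eqref{xi_eq} and \eqref{xn_eq}, the latter equals $x_n(\omega)$ outside another such set. Therefore
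$$d_n(R,\mathrm{id})\leq\mu\{x_m\circ R\neq y\}+\mu\{\pi_{m,n}\circ y\neq x_n\}<\eta+2\varepsilon<3\varepsilon,$$
so $R\in U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro_thm2}]
By Lemma \ref{dense_lem} and Proposition \ref{main_prop}, the map $\Psi$ satisfies the hypotheses of Fact \ref{category_fact}. By Proposition \ref{generate_prop}, $\Aut\times\mathcal{G}$ is a dense $G_\delta$ subset of its domain. Hence comeager many $\alpha\in\Hom(\Gamma,\Aut)$ have the form $R\beta R^{-1}$ with $\beta\in\mathcal{G}$. For such $\alpha$,
$$\overline{\alpha(\Gamma)}=R\,\Ab(q,E)\,R^{-1}.$$
A subgroup has the same centralizer as its closure, so the assertion about centralizers follows from Proposition \ref{centralizer_prop}. The group $\Ab(q,E)$ was constructed from the pair $(q,E)$ alone, and Proposition \ref{type_prop} shows that it determines this pair.
\end{proof}

Taking $\Gamma=\Int$ gives Theorem \ref{intro_thm1}. The comeager set in that theorem can serve as $\mathcal{C}$ in Corollary \ref{intro_cor1}.

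\begin{remark}
Any two comeager sets intersect. So, up to isomorphism of measure spaces, $\Ab(q,E)$ does not depend on the choices made in Proposition \ref{tower_prop}.
\end{remark}

\subsection{The L\'evy property}
Following Gromov and Milman \cite{GrMi}, a Polish group is a \emph{L\'evy group} if it has an increasing sequence of compact subgroups $K_j$, with dense union and normalized Haar measures $\nu_j$, that satisfies the following condition. Whenever $V$ is an open neighborhood of the identity and $S_j\subseteq K_j$ are Borel sets with $\nu_j(S_j)\geq1/2$, we have $\nu_j(VS_j\cap K_j)\to1$. L\'evy groups are extremely amenable \cite{GrMi}.

We use the standard concentration inequality for product measures \cite{Le}. If $A$ is a finite set and $S\subseteq A^N$ has measure at least $1/2$, then the $\varepsilon$-neighborhood of $S$ in the normalized Hamming metric has measure at least $1-e^{-\varepsilon^2N/8}$. The groups of step functions below are those used by Glasner \cite{Gl} in the study of $L_0(\Tor)$.

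\begin{proof}[Proof of Corollary \ref{intro_cor2}]
By Theorem \ref{intro_thm2} it suffices to consider $\Ab(q,E)$. Suppose that $E\neq0$. By Proposition \ref{type_prop}, multiplication by $q$ is a continuous homomorphism of $\Ab(q,E)$ onto $E$. So the group acts on the finite set $E$ without fixed points, and it is not a L\'evy group.

Suppose that $E=0$. We define finite subgroups $K_j\leq D$ by recursion, starting from $K_0=0$. Given $K_{j-1}$, choose $n_j\geq j$ with $K_{j-1}\leq A_{n_j}$. Write $A=A_{n_j}$ and $H=(\Int/p\Int)^j$. Put $C=A^H\times H$, and identify $A$ with the constant functions in $A^H\times\{0\}$. Then $C$ is a $(q,0)$-group, and $\pi(g,h)=g(h)$ is a projection onto $A$. Embed $C$ in $D$ by (T3), and let $K_j=A^H\times\{0\}$.

The groups $K_j$ increase. Their union is $D$, because $K_j\geq A_{n_j}$. By \eqref{dist_eq2}, the restriction of $d_{n_j}$ to $K_j$ is the normalized Hamming metric on $A^H$.

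Every neighborhood $V$ of the identity contains a ball $\{g:d_n(g,\mathrm{id})<\varepsilon\}$, and $d_n\leq d_{n_j}$ for $j\geq n$. For such $j$ and any $S_j\subseteq K_j$, the set $VS_j$ contains the Hamming $\varepsilon$-neighborhood of $S_j$ in $K_j$. If $\nu_j(S_j)\geq1/2$, this neighborhood has measure at least $1-e^{-\varepsilon^2p^j/8}$, which tends to $1$.
\end{proof}

\section{Problems}
Our description of $\Ab$ is by an extension property. By \cite{So2} it is not $L_0(\Tor)$, and we do not know whether it has appeared elsewhere in another form.

\begin{question}
Is there a description of $\Ab$ as a concrete group of functions, or a characterization of it among Polish groups that does not refer to its action?
\end{question}

Theorem \ref{intro_thm1} makes it possible to ask about all elements of the generic centralizer at once. By \cite{RuSa}, a generic transformation lies on a one-parameter subgroup of its centralizer.

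\begin{question}
Does every element of $\Ab$ lie on a one-parameter subgroup?
\end{question}

Commutativity is used twice in an essential way. It allows us to add two projections in Proposition \ref{tower_prop}, and it ensures that the delay in Proposition \ref{main_prop} does not change the law of the names.

\begin{question}
For which countable non-abelian groups is the closure of a generic action unique up to conjugacy? Is this so for the discrete Heisenberg group?
\end{question}

\end{document}
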